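\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newenvironment{condition}[1]
{\begin{list}{}{\setlength{\leftmargin}{42pt}\setlength{\labelwidth}{36pt}}\item[\textbf{#1}]}
{\end{list}}
\newcommand{\cond}[1]{\textup{\textbf{(#1)}}}
\newcommand{\search}[1]{\textup{SEARCH}(#1)}
\newcommand{\Sq}{\mathcal{Q}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\vout}{\mathrm{out}}
\newcommand{\vin}{\mathrm{in}}
\newcommand{\eps}{\varepsilon}

\title{No complexity dichotomy for approximating partition functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact evaluation of the partition function of a symmetric real matrix is either in polynomial time or \#P-hard, and one can decide which from the matrix. The same holds for counting constraint satisfaction problems. A long line of work has sought corresponding classifications for \emph{approximate} evaluation, and has found them in several special cases.

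We show that the general case admits no such classification. For every NP search problem with at most one solution per input, there is a symmetric integer matrix whose partition function is exactly as hard to approximate as that problem is to solve. There is also an unweighted counting constraint satisfaction problem with this property. In particular, some of these approximation problems are equivalent to factoring, and if $\mathrm{P}\ne\mathrm{UP}$ then they have infinitely many different complexities. The existence of a fully polynomial approximation scheme is undecidable, unless $\mathrm{NP}=\mathrm{RP}$. Finally, there is a symmetric integer matrix whose partition function is BQP-complete to approximate with small relative error.
\end{abstract}

\section{Introduction}

A symmetric real $m\times m$ matrix $A$ assigns to every graph $G=(V,E)$ the \emph{partition function}
\[
Z_A(G)=\sum_{\xi:V\to[m]}\ \prod_{\{u,v\}\in E}A_{\xi(u),\xi(v)}.
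\]
The indices of $A$ are called \emph{spins}. A second standard model starts from a finite set $\Gamma$ of relations on a finite domain. An instance $G$ is a set of variables together with constraints that apply relations from $\Gamma$ to tuples of variables, and $Z_\Gamma(G)$ is the number of satisfying assignments. This is the \emph{counting constraint satisfaction problem} for $\Gamma$.

In both models the complexity of exact evaluation is known, and it is \#P-hard except in very special cases. The natural next question is which of these functions can be approximated. We prove that this question has no answer of the kind known for exact evaluation. The approximation problems include a copy of every unambiguous NP search problem, and no algorithm separates the easiest of them from the hardest.

\subsection*{Examples}

Let $C$ be the adjacency matrix of a triangle, let $J$ be the $4\times4$ all-ones matrix, and let $A=J\oplus C$ be their block-diagonal sum. If $G$ is connected and has $n$ vertices, then $Z_A(G)$ is $4^n$ plus the number of $3$-colourings of $G$. This is \#P-hard to compute, but it is easy to approximate with relative error $\eps$. If $(3/4)^n\le\eps$ we output $4^n$. Otherwise $3^n<\eps^{-4}$, and we count the colourings by brute force. So an easy summand can hide a hard one.

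Next let $A=\lambda\lambda^T$ with $\lambda=(2,-1,-1)^T$. Then
\[
Z_A(G)=\prod_{v\in V}\bigl(2^{\deg(v)}+2(-1)^{\deg(v)}\bigr),
\]
which vanishes exactly when $G$ has a vertex of degree one. So mixed signs allow a matrix to test degrees exactly.

Our constructions combine these two effects. An easy summand will hide a hard one on all graphs except those that are close to a prescribed geometric shape.

\subsection*{Complexity}

For exact evaluation, Dyer and Greenhill~\cite{DG} proved a dichotomy between polynomial time and \#P-hardness for symmetric 0-1 matrices. It was extended to nonnegative matrices by Bulatov and Grohe~\cite{BG}, to real matrices by Goldberg, Grohe, Jerrum and Thurley~\cite{GGJT}, and to complex matrices by Cai, Chen and Lu~\cite{CCL}. In each case the criterion is decidable in polynomial time. Bulatov~\cite{Bul} proved the dichotomy for $Z_\Gamma$, and Dyer and Richerby~\cite{DR} showed that it is decidable. Cai and Chen~\cite{CC} allowed complex weights, and Liu and Meng~\cite{LM} recently proved that their criterion is decidable too.

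The classification of approximation problems was begun by Dyer, Goldberg, Greenhill and Jerrum~\cite{DGGJ}. They identified three classes: problems with a fully polynomial randomised approximation scheme (FPRAS), problems equivalent to counting independent sets in bipartite graphs (\#BIS), and NP-hard problems. These classes account for every $Z_\Gamma$ on a two-element domain~\cite{DGJ}. Classifications into a few classes are also known on arbitrary domains when all unary weights are available~\cite{CDG,GJfield}. For symmetric 0-1 matrices with no exactly tractable component, approximation is \#BIS-hard~\cite{GGJ}. With mixed signs, even the sign of a partition function can be \#P-hard to compute~\cite{GJsign}, and real $2\times2$ matrices are studied in~\cite{FGL}. As far as we know, it was open whether a classification of this kind exists for all symmetric matrices or for all sets of relations.

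\subsection*{Results and outline of the proofs}

A \emph{verifier} is a polynomial-time computable function $g(x,y)\in\{-1,0,1\}$, defined for binary strings $x,y$ with $|y|=p(|x|)$, where $p$ is a nondecreasing polynomial. We call $y$ a \emph{witness} for $x$ if $g(x,y)\ne0$. The verifier is \emph{unambiguous} if every $x$ has at most one witness. In that case $\search g$ is the problem of finding the witness for $x$, or reporting that there is none. The class UP consists of the languages $\{x: x\text{ has a witness}\}$ of unambiguous verifiers.

\begin{thm}[Richness Theorem]\label{thm:rich}
Let $g$ be an unambiguous verifier. There are symmetric integer matrices $A$ and $A'$ and a finite set of relations $\Gamma$ such that each of the following problems is polynomial-time equivalent to $\search g$:
\begin{itemize}
\item[(1)] approximating $Z_A$;
\item[(2)] computing the sign of $Z_{A'}$;
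\item[(3)] approximating $Z_\Gamma$.
\end{itemize}
Moreover, $Z_A(G)>0$ and $Z_{A'}(G)\neq0$ for every graph $G$.
\end{thm}

All the reductions are deterministic. The reductions from $\search g$ to (1) and (2) use only simple connected graphs of bounded degree.

\begin{cor}\label{cor:ladder}
The following hold for each of the three types of problem in Theorem~\ref{thm:rich}.
\begin{itemize}
\item[(1)] Some problem of this type is polynomial-time equivalent to integer factoring.
\item[(2)] If $\mathrm P\ne\mathrm{UP}$, then there are infinitely many pairwise inequivalent problems of this type that are neither solvable in polynomial time nor NP-hard.
\end{itemize}
\end{cor}

Part (1) is also an obstacle to a dichotomy for randomised algorithms. An FPRAS for that problem would factor integers in randomised polynomial time, while NP-hardness under randomised reductions would give $\mathrm{NP}\subseteq\mathrm{coAM}$.

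Even the two extremes cannot be told apart effectively.

\begin{thm}[Undecidability Theorem]\label{thm:undec}
From a Turing machine $M$ one can compute a symmetric integer matrix $A$ and a finite set of relations $\Gamma$ with the following properties.
\begin{itemize}
\item[(1)] If $M$ does not halt, then $Z_A$ and $Z_\Gamma$ can be approximated in deterministic polynomial time.
\item[(2)] If $M$ halts, then computing the sign of $Z_A$ is \#P-hard, and approximating $Z_\Gamma$ is NP-hard.
\end{itemize}
Hence, unless $\mathrm{NP}=\mathrm{RP}$, the existence of an FPRAS is undecidable in both models.
\end{thm}

With mixed signs, the possible complexities are not confined to classical computation.

\begin{thm}[Quantum Theorem]\label{thm:bqp}
There is a symmetric integer matrix $A$, with $Z_A(G)>0$ for all $G$, such that approximating $Z_A$ is BQP-complete. That is, a bounded-error quantum algorithm approximates $Z_A$ in polynomial time, and every promise problem in BQP reduces to approximating $Z_A$ with relative error $1/20$.
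\end{thm}

All three theorems come from one construction. We build a matrix $E$ of rank one and a matrix $B$, and take a direct sum of copies of the two. The complexity then lies in the ratio $\rho(G)=Z_B(G)/Z_E(G)$. We arrange that $\rho$ carries out a computation on graphs that encode a certain grid-like structure, and that each departure from this structure multiplies our bound on $|\rho|$ by $1/4$. Wrong degrees are penalised by making $Z_E$ larger. Squares of the grid that fail to close are penalised by making $Z_B$ smaller. A graph with many defects therefore has negligible $\rho$, and on a graph with few defects we can enumerate what happens near the defects.

The difficulty is that the penalty for a defect is only a constant. In an ordinary encoding of a computation, one defect can disable the acceptance test and release exponentially many configurations, which would outweigh the penalty. Even without defects, the input may be a torus on which the computation never starts. So we need encodings in which $k$ defects release at most $2^{O(k)}$ configurations, on every input. We obtain them from two devices. Each variable of the computation gets a private copy of the entire verification. In addition, each node carries a path whose length acts as a time stamp, so that a cyclic dependency must contain a defect.

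\subsection*{Preliminaries}

Input graphs may have loops and parallel edges, and a loop adds two to the degree. To \emph{approximate} a function $Z$ is to compute, from an instance $G$ and $\eps\in(0,1)$, a rational $\widehat Z$ with $|\widehat Z-Z(G)|\le\eps|Z(G)|$. Polynomial time means time polynomial in $|G|$ and $1/\eps$. Reductions are polynomial-time Turing reductions, and they must succeed for all admissible answers of an approximation oracle.

A \emph{weighted language} has a finite domain whose elements carry positive rational weights, and finitely many constraint functions with nonnegative rational values. Its partition function sums, over all assignments, the product of the weights of the assigned elements and the values of the constraints. If two weighted languages use the same function symbols, their \emph{direct sum} is defined on the disjoint union of the domains, with value zero on tuples that meet both parts. For matrices and for weighted languages alike, a connected instance $G$ satisfies $Z_{E\oplus B}(G)=Z_E(G)+Z_B(G)$.

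Partition functions are multiplicative over the components of the instance, and isolated vertices contribute a known positive constant. It therefore suffices to treat connected instances with at least one edge or constraint. We call such instances \emph{proper}. For $d\in\mathbb N^k$ we write $|d|=\sum_jd_j$ and $\lambda^d=\prod_j\lambda_j^{d_j}$.

\section{Frames}\label{sec:frames}

We first describe the computations in an intermediate model. Fix a finite set $\Pi$ of \emph{directions}, a set $\Sq$ of pairs of distinct directions, and a finite set of \emph{labels}.

A \emph{frame} $X$ is a finite set of labelled \emph{nodes}, with a partial injection on the nodes for each $\pi\in\Pi$. We denote this injection by $\pi$ as well, and call a pair $(v,\pi v)$ a \emph{$\pi$-edge}. A \emph{hole} is a pair $(v,\pi)$ with $\pi v$ undefined, or a pair $(v,\pi^{-1})$ with $\pi^{-1}v$ undefined. A node with a hole is \emph{exposed}.

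A node $v$ is \emph{sound} if it is not exposed and, for every $(\pi,\pi')\in\Sq$, the nodes $\pi\pi'v$ and $\pi'\pi v$ are defined and equal. Otherwise it is \emph{faulty}. Let $h(X)$ be the number of holes and $\varphi(X)$ the number of faulty nodes. The frame is \emph{perfect} if $\varphi(X)=0$.

A \emph{template} consists of a finite set $\Omega$ of \emph{states} and a relation $R_\pi\subseteq\Omega^2$ for each direction. Every state has a label and a rational weight in $[-1,1]$. A \emph{configuration} of $X$ assigns to each node a state with the label of that node, in such a way that every $\pi$-edge satisfies $R_\pi$. Its weight is the product of the weights of the assigned states.

A \emph{boundary condition} $\beta$ assigns states to the exposed nodes. We write $W(X,\beta)$ for the total weight of the configurations that extend $\beta$. For a perfect frame we write simply $W(X)$.

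\paragraph*{The Stability Condition.}
Let $c$ be a positive integer. A template is \emph{$c$-stable} if it satisfies:
\begin{condition}{(S)}
$|W(X,\beta)|\le c^{\varphi(X)}$ for every frame $X$ and every boundary condition $\beta$.
\end{condition}
The next two lemmas supply the templates that we need. They are proved in Section~\ref{sec:proofs-frames}.

\begin{lemma}[Search Lemma]\label{lem:search}
From a verifier $g$ one can compute a template with weights in $\{-1,1\}$ and an integer $c$ such that the following hold. If $g$ is nonnegative, all weights can be taken to be $1$.
\begin{itemize}
\item[(1)] Given $x$ and $I\subseteq[p(|x|)]$, one can construct in polynomial time a connected perfect frame $X$ with
\[
W(X)=\sum_{y:\ y_i=0\text{ for all }i\in I}g(x,y).
\]
\item[(2)] If $g$ is unambiguous, then the template is $c$-stable, and $W(X,\beta)$ can be computed in time $c^{\varphi(X)}\mathrm{poly}(|X|)$ with an oracle for $\search g$.
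\end{itemize}
\end{lemma}

\noindent\textit{Proof sketch.}
The intended frame is a stack of copies of a computation tableau, one copy for each position of the tableau. Corresponding positions in the copies are joined by a wire that carries a single value. Each copy is responsible for one wire. In an arbitrary frame, a wire has a forced value unless it is broken, or it is a closed loop, or the copy responsible for it is damaged. Each of these events can be charged to a faulty node.

\begin{lemma}[Circuit Lemma]\label{lem:circuit}
There is a $64$-stable template such that the following hold.
\begin{itemize}
\item[(1)] For every promise problem in BQP there is a polynomial-time map from inputs to connected perfect frames $X$, with $W(X)\in[0,\frac13]$ for yes-instances and $W(X)\in[\frac23,1]$ for no-instances.
\item[(2)] A bounded-error quantum algorithm estimates $W(X,\beta)$ with additive error $\delta$ in time polynomial in $|X|$, $64^{\varphi(X)}$ and $1/\delta$.
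\end{itemize}
\end{lemma}

\noindent\textit{Proof sketch.}
The frame describes a network of orthogonal gates. After we fix the states of at most $\varphi(X)$ gates, the network is acyclic. Its value is then an entry of an orthogonal matrix.

\section{The General Case}\label{sec:general}

We now pass from templates to partition functions. Let $E$ and $B$ be two matrices, or two weighted languages with the same function symbols. Suppose that $Z_E$ is positive on proper instances and computable in polynomial time, and put $\rho=Z_B/Z_E$.

\paragraph*{The Realisation Conditions.}
The first condition says that $\rho$ can simulate perfect frames. The other two say that it does little else.
\begin{condition}{(R1)}
From a nonempty connected perfect frame $X$ one can compute in polynomial time a proper instance $G_X$ with $\rho(G_X)=W(X)$.
\end{condition}
\begin{condition}{(R2)}
For every proper $G$, either $|\rho(G)|\le\frac14$ or $\rho(G)=W(X)$ for some perfect frame $X$.
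\end{condition}
\begin{condition}{(R3)}
Given a proper $G$ and $k\in\mathbb N$, one can compute in time $2^{O(k)}\mathrm{poly}(|G|)$ a frame $X$ with $\varphi(X)\le k$ and a possibly empty list of boundary conditions $\beta_i$ and rationals $\gamma_i$, such that
\[
\sum_i|\gamma_i|\le1\qquad\text{and}\qquad\Bigl|\rho(G)-\sum_i\gamma_iW(X,\beta_i)\Bigr|\le4^{-k}.
\]
\end{condition}
The following two lemmas are proved in Section~\ref{sec:proofs-general}.

\begin{lemma}[Matrix Lemma]\label{lem:matrix}
From a template and an integer $c\geq1$ one can compute symmetric integer matrices $E$ and $B$ that satisfy \cond{R1}, with every $G_X$ simple and of bounded degree. If the template is $c$-stable, they also satisfy \cond{R2} and \cond{R3}.
\end{lemma}

\begin{lemma}[Language Lemma]\label{lem:language}
From a template with nonnegative weights and an integer $c\geq1$ one can compute weighted languages $E$ and $B$ that satisfy \cond{R1}. If the template is $c$-stable, they also satisfy \cond{R2} and \cond{R3}.
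\end{lemma}

We can now derive the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:rich}]
Let $g$ be any unambiguous verifier. Apply the Search Lemma and then the Matrix Lemma, and form $E\oplus B\oplus B$. On proper graphs its partition function is
\begin{equation}\label{eq:sum}
Z(G)=Z_E(G)\bigl(1+2\rho(G)\bigr).
\end{equation}
For a perfect frame, $W(X)$ is an integer of absolute value at most one, by \cond S. So \cond{R2} gives $|1+2\rho(G)|\ge\frac12$. If $g$ is nonnegative, it gives $1+2\rho(G)\ge\frac12$.

To approximate $Z(G)$, apply \cond{R3} with the least $k$ such that $4^{-k}\le\eps/4$. Compute each $W(X,\beta_i)$ by part (2) of the Search Lemma. This takes time polynomial in $|G|$ and $1/\eps$, using the oracle for $\search g$. It determines $\rho(G)$ up to $\eps/4$, and hence $Z(G)$ with relative error $\eps$. In particular, it determines the sign of $Z(G)$.

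Conversely, part (1) of the Search Lemma and \cond{R1} give, for any $x$ and $I$, a graph $G$ with the following property. If $x$ has a witness $y$ that vanishes on $I$, then $\rho(G)=g(x,y)$. Otherwise $\rho(G)=0$. Deciding which case holds for $I=\emptyset$ and for each singleton $I$ solves $\search g$.

The verifiers $g$, $|g|$ and $-|g|$ have the same search problem. Let $A$ be the matrix obtained from $|g|$. Then $Z_A$ is positive, and the two cases give $Z_A/Z_E=3$ and $Z_A/Z_E=1$. An approximation with $\eps=1/5$ distinguishes them. Let $A'$ be the matrix obtained from $-|g|$. Then the two cases give $Z_{A'}/Z_E=-1$ and $Z_{A'}/Z_E=1$, so the sign distinguishes them. This proves (1) and (2).

For (3), repeat the argument for $|g|$ with the Language Lemma in place of the Matrix Lemma. This gives a weighted language, and Lemma~\ref{lem:weights} below converts it into an equivalent set of relations.
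\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ladder}]
For (1), let the witness for an integer be the sorted list of its prime factors, padded in a fixed way. Primality can be tested in polynomial time, so this defines an unambiguous verifier.

For (2), associate a language $L_g$ with each unambiguous verifier $g$. It contains the string $x1^i0^{p(|x|)-i}$, where $0\le i\le p(|x|)$, if $x$ has a witness $y$ and either $i=0$ or $y_i=1$. This language is in NP and is equivalent to $\search g$. The length of the string determines $|x|$. If $\mathrm P\ne\mathrm{UP}$, we can choose $g$ with $L_g\notin\mathrm P$.

We use Ladner's theorem in the form given by its proof~\cite{Lad}. For every decidable $L\notin\mathrm P$ there is a set $K\subseteq\mathbb N$, decidable in polynomial time from unary input, such that $L'=\{z\in L:|z|\in K\}$ is not in P and $L$ does not reduce to $L'$. Take $L=L_g$. Then $L'=L_{g'}$, where $g'$ agrees with $g$ when $|x|+p(|x|)\in K$ and is zero otherwise. So $\search{g'}$ is strictly easier than $\search g$. It is neither in polynomial time nor NP-hard. Iterating gives an infinite strictly descending chain, and we apply Theorem~\ref{thm:rich} to each member.
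\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Let $x$ encode a number $s$ in unary, a Boolean formula $\psi$ with $n$ variables, and an integer $0\le\ell\le2^n$. Let $y$ consist of a bit $b$, a string $y'\in\{0,1\}^n$, and padding zeros. If $M$ halts within $s$ steps, put $g(x,y)=1$ when $b=0$ and $y'$ satisfies $\psi$, and put $g(x,y)=-1$ when $b=1$ and $y'<\ell$ as a binary number. In all other cases put $g(x,y)=0$.

Construct $A=E\oplus B\oplus B$ from $g$, and construct $\Gamma$ from $\max(g,0)$, as in the proof of Theorem~\ref{thm:rich}. These constructions are effective whether or not the verifier is unambiguous.

If $M$ does not halt, then $g$ is identically zero. The approximation algorithms in the proof of Theorem~\ref{thm:rich} then need no oracle.

Suppose that $M$ halts within $s$ steps, and let $\#\psi$ be the number of satisfying assignments of $\psi$. Part (1) of the Search Lemma and \cond{R1} do not require stability. They give a graph with $Z_A/Z_E=1+2(\#\psi-\ell)$. Its sign tells us whether $\#\psi\ge\ell$, so binary search computes $\#\psi$. In the same way we obtain an instance for which $Z_\Gamma$ is a known positive multiple of $1+2\,\#\psi$. Approximating this value decides whether $\psi$ is satisfiable.
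\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bqp}]
Apply the Matrix Lemma to the template of the Circuit Lemma, and let $A=E\oplus E\oplus B$. On proper graphs, $Z_A=Z_E\cdot(2+\rho)$. By \cond{R2} and \cond S we have $2+\rho\in[1,3]$. So it suffices to estimate $\rho$ with additive error $\eps$. We do this using \cond{R3} and part (2) of the Circuit Lemma, reducing the failure probability of each estimate by repetition.

For hardness, part (1) of the Circuit Lemma and \cond{R1} give graphs with $2+\rho\le7/3$ for yes-instances and $2+\rho\ge8/3$ for no-instances. Relative error $1/20$ separates these cases.
\end{proof}

\section{Outline of the paper}

Section~\ref{sec:related} discusses the sources of our methods and the cases that remain open. Section~\ref{sec:tools} contains four general tools. The two templates are constructed in Section~\ref{sec:proofs-frames}, and the Matrix and Language Lemmas are proved in Section~\ref{sec:proofs-general}.

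\section{Related Work}\label{sec:related}

The strategy of refuting a dichotomy by embedding a whole complexity class is that of Feder and Vardi~\cite{FV}, who applied it to logical classes slightly larger than constraint satisfaction. The closest earlier result on approximate counting that we know is due to Bordewich~\cite{Bor}. He proved an analogue of Ladner's theorem for approximation problems in \#P, but the resulting problems are not partition functions of a fixed matrix or language.

It is well known that one component of a target graph can dominate another; see Kelk~\cite{Kel} and~\cite{GGJ}. Undecidability for inequalities between homomorphism densities was proved by Hatami and Norine~\cite{HN}, in a setting where the target varies and the input graphs are fixed. Our encoding of computations by tiles is classical~\cite{Ber,Cook}. Viewing a matrix through power sums of vectors goes back to Szegedy~\cite{Sze}, and the removal of weights in Lemma~\ref{lem:weights} follows Bulatov et al.~\cite{BDG}.

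Additive approximation of tensor networks is known to be BQP-complete~\cite{AL}. Approximation with small relative error is typically \#P-hard for the partition functions that arise from quantum circuits~\cite{GG}. In Theorem~\ref{thm:bqp}, the summand $E$ supplies the scale of the additive approximation, and stability makes this scale valid for every input graph.

Our results have three limitations. First, the matrices are direct sums and the sets of relations do not allow variables to be pinned to constants. Classifications may still exist for connected matrices, or for languages with all constants. Second, the Matrix Lemma uses negative entries, so the case of nonnegative symmetric matrices remains open. Third, we embed unambiguous search problems and not all of NP. We also say nothing about the complexity of \#BIS, for which Liu and Yin~\cite{LY} recently gave a subexponential approximation algorithm.

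\section{Technical Tools}\label{sec:tools}

\subsection{Power Sums}

A \emph{power sum} in $k$ variables is a function $F(d)=\sum_\lambda n_\lambda\lambda^d$ on $\mathbb N^k$, where $\lambda$ ranges over a finite subset of $\mathbb Z^k$ and the coefficients $n_\lambda$ are \emph{positive} rationals. Every power sum satisfies $|F(d)|\le K^{|d|}$ for all $d\neq0$, for a suitable integer $K\ge1$.

\begin{lemma}[Interpolation Lemma]\label{lem:interp}
Let $R$ be an odd positive integer. The following power sums exist and can be computed.
\begin{itemize}
\item[(1)] A power sum in $k$ variables with prescribed rational values at all $d$ such that $|d|$ is odd and at most $R$.
\item[(2)] For any positive integer $\Lambda$, a power sum $e$ in one variable with $e(d)=1$ for odd $d\le R$, and $e(d)\ge\Lambda^d$ for all other $d\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Distinct monomials are linearly independent as functions on $\mathbb Z^k$. Hence the vectors $(\lambda^d)_d$, indexed by the exponents $d$ in question, span the whole space as $\lambda$ ranges over $\mathbb Z^k$. Write the prescribed vector as a rational combination of them. Since $|d|$ is odd, we can make a negative coefficient positive by replacing $\lambda$ with $-\lambda$. This proves (1).

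For (2), let $e_0$ be a power sum that equals $1$ at all odd $d\le R$, and suppose that $|e_0(d)|\le K^d$ for $d\geq1$. Put $Y=\Lambda+K$ and $m=(R+1)/2$. For $0\le i\le m$ let
\[
y_i=Y+i,\qquad c_i=\Bigl(y_i\prod_{j\ne i}(y_i^2-y_j^2)\Bigr)^{-1},\qquad\text{and set}\qquad e_1(d)=\sum_i|c_i|\,\bigl(\mathrm{sgn}(c_i)\,y_i\bigr)^d .
\]
If $d$ is even, then $e_1(d)\ge|c_0|Y^d$. If $d=2a+1$, then $e_1(d)$ is the divided difference of $z\mapsto z^a$ at $y_0^2,\dots,y_m^2$. This is zero for $a<m$, that is, for $d\le R$. For $a\ge m$ it is the complete homogeneous symmetric polynomial of degree $a-m$ in these numbers, so it is at least $Y^{d-R-2}$.

Let $\gamma=\min(|c_0|,Y^{-R-2})$ and $e=e_0+e_1/\gamma$. Then $e(d)=1$ for odd $d\le R$. For all other $d\ge1$ we have $e(d)\ge Y^d-K^d\ge\Lambda^d$.
\end{proof}

\subsection{Closing Squares}

Put $\theta=4|\Sq|+1$. The next lemma adds a penalty for faulty nodes to any template.

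\begin{lemma}[Square Lemma]\label{lem:square}
From a template and a positive integer $Q$ one can compute a template with the same labels and with the following property. Its states are pairs whose first entry is an old state. For every frame $X$ and boundary condition $\beta'$, with first entries $\beta$, its value is
\[
W'(X,\beta')=N(X,\beta')\,W(X,\beta),\qquad\text{where}\quad 0\le N(X,\beta')\le Q^{\theta h(X)-\varphi(X)}.
\]
The factor $N$ is computable in polynomial time and equals $1$ on perfect frames. If the old weights are nonnegative, so are the new ones.
\end{lemma}

\begin{proof}
For each $(\pi,\pi')\in\Sq$, extend the state by four \emph{corner values} $z_1,\dots,z_4\in[Q^4]$, and multiply its weight by $Q^{-4}$. Add the requirements
\begin{align*}
z_1(v)&=z_2(\pi v), & z_4(v)&=z_3(\pi v) &&\text{on every $\pi$-edge},\\
z_2(v)&=z_3(\pi'v), & z_1(v)&=z_4(\pi'v) &&\text{on every $\pi'$-edge}.
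\end{align*}
The corner values are independent of the old states, so $W'$ factorises as claimed, and $N$ is a product with one factor for each pair in $\Sq$.

Fix one pair. The equations define a graph of maximum degree two on the corners $(v,i)$. A component with $s$ corners contributes $Q^{4-s}$ if it contains no corner of an exposed node. Otherwise it contributes $Q^{-s}$ or $0$. Hence $N$ is computable in polynomial time.

Along a component the index $i$ advances cyclically:
\[
(v,1),\quad(\pi v,2),\quad(\pi'\pi v,3),\quad(\pi^{-1}\pi'\pi v,4),\quad(\pi'^{-1}\pi^{-1}\pi'\pi v,1),\quad\dots
\]
So $(v,1)$ lies on a $4$-cycle exactly when $\pi\pi'v$ and $\pi'\pi v$ are defined and equal. Call $v$ \emph{open} for this pair if that fails. There are three kinds of component.
\begin{itemize}
\item A $4$-cycle contributes at most $1$, and exactly $1$ in a perfect frame.
\item A cycle of length $4\ell$ with $\ell\ge2$ contains $(v,1)$ for $\ell$ open nodes $v$. It contributes at most $Q^{4-4\ell}\le Q^{-\ell}$.
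\item A path that contains $(v,1)$ for $\ell$ nodes $v$, all necessarily open, contributes at most $Q^{4-\ell}$.
\end{itemize}
Each hole in direction $\pi$ or $\pi'$ accounts for two path ends, so there are at most $h(X)$ paths. Thus the factor for this pair is at most $Q^{4h(X)-o}$, where $o$ is the number of open nodes.

A faulty node is exposed or is open for some pair. So the numbers $o$ sum to at least $\varphi(X)-h(X)$, and the bound follows.
\end{proof}

\subsection{Time Stamps}

Suppose that the directions include $t$ and $w_1,\dots,w_k$, and that $(w_i,t)\in\Sq$ for all $i$. Suppose also that each label specifies bits $f_1,\dots,f_k$ and a \emph{kind}, which is one of \emph{cell}, \emph{stem}, \emph{tip} and \emph{spare}. Consider the following rules on labels.
\begin{condition}{(M1)}
A $w_i$-edge joins two cells or two non-cells.
\end{condition}
\begin{condition}{(M2)}
A $t$-edge that leaves a cell or a stem enters a stem or a tip with the same bits.
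\end{condition}
\begin{condition}{(M3)}
A $w_i$-edge that leaves a stem or a tip with $f_i=0$ enters a stem.
\end{condition}
A \emph{link} is a $w_i$-edge that leaves a cell with $f_i=0$.

\begin{lemma}[Time Stamp Lemma]\label{lem:mast}
\leavevmode
\begin{itemize}
\item[(1)] Let $X$ be a frame that obeys the rules. Then one can find in polynomial time a set $U$ of at most $\varphi(X)$ cells that contains all exposed cells and meets every directed cycle of links.
\item[(2)] Let $V$ be a set of $n$ cells, with bits and with permutations $w_1,\dots,w_k$, and suppose that there is no directed cycle of links. On $V\times\mathbb Z_{n+1}$, let $w_i$ act on the first coordinate and let $t$ add one to the second. Then the nodes outside $V\times\{0\}$ can be labelled as non-cells, in polynomial time, so that the rules hold.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The \emph{mast} of a cell $v$ is the sequence $v,tv,t^2v,\dots$, continued as long as the current node is a cell or a stem and $t$ is defined on it. By \cond{M2}, no node of the mast after the first is a cell. Since $t$ is injective, the mast is finite, and the masts of different cells are disjoint. Let $U$ be the set of cells whose mast contains a faulty node. Then $|U|\le\varphi(X)$, and $U$ contains the exposed cells.

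If $v\notin U$, its mast ends at a tip $t^{\hgt(v)}v$ with $\hgt(v)\ge1$. Let $(v,w_iv)$ be a link between cells outside $U$. All nodes of the mast of $v$ are sound, so $t^jw_iv=w_it^jv$ for $j\le\hgt(v)$. By \cond{M2} and \cond{M3}, these nodes are stems for $1\le j\le\hgt(v)$. Hence $\hgt(w_iv)>\hgt(v)$. So no cycle of links avoids $U$.

(2) Choose numbers $\hgt(v)\in[n]$ that increase strictly along links. Give $(v,j)$ the bits of $v$. Make it a stem if $0<j<\hgt(v)$, a tip if $j=\hgt(v)$, and spare if $j>\hgt(v)$. All three rules then hold.
\end{proof}

\subsection{Removing Weights}

\begin{lemma}\label{lem:weights}
From a weighted language one can compute a finite set of relations $\Gamma$ with the following property. Each instance of either problem can be recognised as having value zero, or can be transformed into an instance of the other problem with the same value up to a known positive factor, in polynomial time.
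\end{lemma}

\begin{proof}
Scale the element weights and the constraint functions so that all values are integers. Replace each element by as many copies as its weight. These steps change values only by known factors.

For each function $f$, add new elements $(f,a,i)$, where $a$ is a tuple of old elements and $1\le i\le f(a)$. Let $R_f$ consist of all tuples $(a,(f,a,i))$, and let $\Gamma$ be the set of these relations. An instance of the weighted problem becomes an instance for $\Gamma$ when we give each constraint a fresh last variable.

Conversely, consider an instance for $\Gamma$. Its value is zero if some variable occurs last in one constraint and in a non-last position of some constraint. The value is also zero if a variable occurs last in constraints for two different functions. If two $R_f$-constraints share their last variable, identify their other variables coordinatewise and delete one of the two constraints. This preserves the value. When no such step applies, each last variable occurs exactly once, and summing over these variables gives an instance of the weighted problem. In both directions, isolated variables contribute a known factor.
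\end{proof}

\section{The Proofs for Section~\ref{sec:frames}}\label{sec:proofs-frames}

In both templates we impose rules on labels by deleting from the relations $R_\pi$ all pairs of states whose labels violate them. A frame that violates a rule has value zero, and this can be checked in polynomial time. So in proving upper bounds we assume that the rules hold.

\subsection{Tableaux}

Given a verifier $g$, construct a deterministic one-tape Turing machine that works between end markers $\triangleright$ and $\triangleleft$. Its tape alphabet includes input symbols $0,1$, witness symbols $\hat0,\hat1$, and a blank $\square$. The machine accepts only if the tape initially reads
\[
\triangleright\,x\,\hat y\,\square\cdots\square\,\triangleleft\qquad\text{with }|y|=p(|x|)\text{ and }g(x,y)\ne0.
\]
It accepts by returning to the left end and remaining there for ever, in a state $q_+$ or $q_-$ according to the sign of $g(x,y)$. It rejects if it runs out of space. With polynomially many blanks, it accepts every such tape in polynomial time. For nonnegative $g$ we omit $q_-$.

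Let $\Delta$ be the set of tape symbols and pairs of a machine state and a tape symbol. A \emph{tile} is a triple in $(\Delta\cup\{\#\})\times\Delta\times(\Delta\cup\{\#\})$. It describes a tape position and its two neighbours, and $\#$ stands for a missing neighbour. Let $\Sigma$ be the set of tiles. There is a function $\tau:\Sigma\to\Delta$ that gives the content of a position after one step.

A \emph{picture} is a rectangle with at least two rows and two columns, in which each inner position of the bottom row has a \emph{mark} from $\{0,1,\square,\hat0,?\}$. A \emph{tiling} assigns tiles $(\delta_1,\delta_2,\delta_3)$ to the positions, subject to the following conditions.
\begin{itemize}
\item We have $\delta_1=\#$ exactly in the left column, and $\delta_3=\#$ exactly in the right column.
\item In the bottom row, $\delta_2$ is $\triangleright$ with the initial machine state at the left end, and $\triangleleft$ at the right end. Elsewhere in that row $\delta_2$ equals the mark, except that the mark $?$ permits both $\hat0$ and $\hat1$.
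\item At the top left position, $\delta_2$ is $(q_+,\triangleright)$ or $(q_-,\triangleright)$.
\item If $\delta'$ is directly to the right of $\delta$, then $(\delta_2,\delta_3)=(\delta_1',\delta_2')$.
\item If $\delta'$ is directly above $\delta$, then $\delta'_2=\tau(\delta)$.
\end{itemize}
The rows of a tiling are the successive steps of an accepting run, so a tiling is determined by its bottom row. The marks determine $x$. Hence, if $g$ is unambiguous, \emph{every picture has at most one tiling}. With one call to $\search g$ and a simulation of the machine, we can find this tiling or see that there is none.

\subsection{The Search Template}

\begin{proof}[Proof of Lemma~\ref{lem:search}, the Search Lemma]
The directions are $r,u,w,t$, and $\Sq=\{(r,u),(w,t)\}$. Every label has a kind and one bit $f$, and we impose \cond{M1}--\cond{M3} with $k=1$ and $w_1=w$.

The label of a cell contains further information: a mark, four flags called \emph{left}, \emph{right}, \emph{bottom} and \emph{top}, and two signs $\xi,\eta\in\{-,0,+\}$. No cell is both left and right, or both bottom and top. A cell with $\xi=\eta=0$ is a \emph{root}. We impose the following further rules.
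\begin{condition}{(P1)}
An $r$-edge or a $u$-edge joins two cells or two non-cells.
\end{condition}
\begin{condition}{(P2)}
Let $(v,v')$ be an $r$-edge between cells. Then $v$ and $v'$ agree in $\eta$ and in the flags bottom and top. The cell $v$ is right if and only if $v'$ is left. If $v$ is not right, then $(\xi(v),\xi(v'))$ is one of $(-,-)$, $(-,0)$, $(0,+)$, $(+,+)$.
\end{condition}
\begin{condition}{(P3)}
The same rule holds for $u$-edges, with $\xi$, left and right exchanged with $\eta$, bottom and top.
\end{condition}
\begin{condition}{(P4)}
A $w$-edge that leaves a cell with $f=1$ enters a root.
\end{condition}

Each non-cell label has a single state. The states for a cell label are the tiles that its flags and mark allow, according to the first three conditions on tilings. We impose the fourth condition on each $r$-edge that leaves a cell that is not right. We impose the fifth on each $u$-edge that leaves a cell that is not top. The two ends of a link must carry the same tile. A state has weight $-1$ if its label is a root with the flags left and top and its tile has $\delta_2=(q_-,\triangleright)$. All other states have weight $1$. Put $c=|\Sigma|^3$.

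\paragraph*{Part (1).}
Take an $a\times b$ picture whose bottom row is marked with $x$, then with $p(|x|)$ witness marks, and then with blanks. The witness marks are $\hat0$ at the positions in $I$ and $?$ elsewhere. Choose $a$ and $b$ polynomially large, so that all accepting runs fit. Let $n=ab$, and enumerate the positions of the picture as $(i_\ell,j_\ell)$ for $\ell\in\mathbb Z_n$.

The cells are the triples $(i,j,\ell)\in\mathbb Z_a\times\mathbb Z_b\times\mathbb Z_n$, and $r$, $u$ and $w$ add one to the respective coordinates. Give $(i,j,\ell)$ the flags and the mark of position $(i,j)$, with an arbitrary mark where the picture has none. Using representatives $0\le i<a$ and $0\le j<b$, put
\[
\xi=\mathrm{sgn}(i-i_\ell),\qquad\eta=\mathrm{sgn}(j-j_\ell),\qquad f=1\iff(i,j)=(i_{\ell+1},j_{\ell+1}).
\]
Rules \cond{P2}--\cond{P4} hold. For each position, the links form a single path through all $n$ layers. Add non-cells by part (2) of the Time Stamp Lemma, letting $r$ and $u$ act on the cell coordinate. This gives a connected perfect frame that obeys all the rules.

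A configuration of this frame consists of one tiling of the picture, repeated in every layer. The top left position is a root in exactly one layer. So the configuration that belongs to a witness $y$ has weight $g(x,y)$. This proves (1).

\paragraph*{Part (2).}
Let $g$ be unambiguous, and let $X$ be any frame that obeys the rules. We first attach a set of cells to each root $v_0$.

From $v_0$, follow $r$ until reaching a right cell or a hole. Also follow $r^{-1}$ from $v_0$ until reaching a left cell or a hole. By \cond{P2}, the first walk sees only $\xi=+$ after its start, and the second only $\xi=-$. So neither returns to $v_0$, and both terminate by injectivity. They form a row of cells $v_{i,0}=r^iv_0$, all with $\eta=0$. From each cell of this row, follow $u$ until a top cell or a hole, and follow $u^{-1}$ until a bottom cell or a hole. These walks terminate by \cond{P3}. Write $v_{i,j}=u^jv_{i,0}$, and call the set of all these cells the \emph{region} of $v_0$.

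\smallskip
\noindent\textit{Claim 1. The regions of different roots are disjoint.}

We have $\xi(v_{i,j})=\mathrm{sgn}(i)$ and $\eta(v_{i,j})=\mathrm{sgn}(j)$. So we can recover the root from any cell of its region. Move by $u^{-1}$ while $\eta=+$, or by $u$ while $\eta=-$. Then move by $r^{-1}$ while $\xi=+$, or by $r$ while $\xi=-$. This procedure depends only on the starting cell, which proves the claim.

\smallskip
\noindent\textit{Claim 2. If all cells in the region of $v_0$ are sound, then all configurations of $X$ give $v_0$ the same tile. With the oracle, we can find the only possible tile, or see that there is no configuration, in polynomial time.}

None of the walks meets a hole. Consider two consecutive columns $i$ and $i+1$. We show by induction on $|j|$ that they contain the same indices $j$, and that $rv_{i,j}=v_{i+1,j}$. Suppose this holds for $j$. By \cond{P2}, the two cells agree in the flags bottom and top, so either both columns continue or both stop. Going up, soundness of $v_{i,j}$ gives
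\[
rv_{i,j+1}=ruv_{i,j}=urv_{i,j}=v_{i+1,j+1}.
\]
Going down, soundness of $v_{i,j-1}$ gives $urv_{i,j-1}=rv_{i,j}=v_{i+1,j}$, and hence $rv_{i,j-1}=v_{i+1,j-1}$.

So the region is a rectangle. By \cond{P2} and \cond{P3}, the four flags occur exactly on its four sides. The marks in its bottom row make it a picture, and every configuration of $X$ restricts to a tiling of this picture. There is at most one such tiling, and we can find it. This proves the claim.

\smallskip
Each cell has at most one incoming link and at most one outgoing link. So the links divide the cells into paths and cycles, which we call \emph{wires}. A configuration is determined by one tile for each wire. Call a wire \emph{certified} if it contains a root whose region is entirely sound. By Claim~2, there is at most one choice of tile for a certified wire.

A wire that is not certified is of one of three types.
\begin{itemize}
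\item It is a cycle. There are at most $\varphi(X)$ such wires, by part (1) of the Time Stamp Lemma.
\item It is a path whose first cell $v$ has $w^{-1}v$ undefined. Then $v$ is faulty, so there are at most $\varphi(X)$ such wires.
\item It is a path whose first cell $v$ has $w^{-1}v$ defined. Then $w^{-1}v$ is a cell with $f=1$, so $v$ is a root by \cond{P4}. The region of $v$ contains a faulty node. By Claim~1, there are at most $\varphi(X)$ such wires.
\end{itemize}
Hence $X$ has at most $|\Sigma|^{3\varphi(X)}=c^{\varphi(X)}$ configurations, each of weight $\pm1$. This proves \cond S. To compute $W(X,\beta)$, find the tiles of the certified wires by Claim~2, and try all choices for the other wires.
\end{proof}

\subsection{The Circuit Template}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}, the Circuit Lemma]
We use the following gates on three qubits: the Toffoli gate, a NOT on the first qubit, the six permutations of the qubits, and $\frac12H_2\otimes H_2\otimes I_2$, where $H_2=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. All of them are orthogonal matrices with rational entries.

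The directions are $w_1,w_2,w_3,t$, and $\Sq$ consists of the three pairs $(w_i,t)$. Labels have a kind and three bits, and we impose \cond{M1}--\cond{M3}. Each non-cell label has a single state, of weight $1$.

The label of a cell also names a gate $O$. Its states are the $64$ pairs $(a,b)\in\{0,1\}^3\times\{0,1\}^3$ of input and output bits, with weight $\langle b|O|a\rangle$. On a $w_i$-edge $(v,v')$ between cells we require $b_i(v)=a_i(v')$. If $f_i(v)=1$, we also require this common bit to be $0$.

Let $X$ be a frame that obeys the rules, and let $U$ be given by part (1) of the Time Stamp Lemma. There are at most $64^{\varphi(X)}$ ways to fix the states on $U$. Fix one that is consistent with $\beta$ and with the edges inside $U$.

No remaining cell is exposed. So each input or output bit of a remaining cell is either fixed, or is tied by a link to exactly one output or input bit of a remaining cell. The links among these cells are acyclic. The remaining cells therefore form a quantum circuit, and the sum over their states is an entry of its orthogonal matrix. This entry has absolute value at most one, and so do the weights of the states on $U$. This proves \cond S with $c=64$. An entry of a circuit can be estimated with additive error $\delta'$ by the Hadamard test, in time polynomial in the size of the circuit and $1/\delta'$. Taking $\delta'=\delta/64^{\varphi(X)}$ and summing proves (2).

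For (1), we use the fact that Toffoli and Hadamard gates, applied to computational basis states, suffice for BQP~\cite{Shi,Aha}. Let $C$ be such a circuit for the given input, preceded by NOT gates that prepare its input from $|0\cdots0\rangle$. Run $C$, copy the output bit to a fresh qubit, and run $C^{-1}$. The amplitude from $|0\cdots0\rangle$ to $|0\cdots0\rangle$ is then the probability that $C$ rejects. The copy can be made with Toffoli and NOT gates. The total number of Hadamard gates is even, so pairing each with a Hadamard gate on one extra qubit does not change the amplitude. Thus our gates suffice. By adding identity gates we can make the circuit connected.

Whenever output $i$ of a gate feeds input $j\ne i$ of another, insert a permutation gate that moves $i$ to $j$. Its other two inputs are prepared as $0$ and its other two outputs are projected to $0$. Now every connection between gates joins an output $i$ to an input $i$. These connections define a partial injection $w_i$ on the gates, and we put $f_i=0$ where it is defined. Extend $w_i$ to a permutation arbitrarily, and put $f_i=1$ on the new edges. Part (2) of the Time Stamp Lemma gives a connected perfect frame whose value is the amplitude above.
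\end{proof}

\section{The Proofs for Section~\ref{sec:general}}\label{sec:proofs-general}

Fix a template and an integer $c\geq1$. Apply the Square Lemma with $Q=4c$. Write $\Omega'$ for the new set of states, $\omega'$ for the new weights, $R'_\pi$ for the new relations, and $W'$ for the new value.

\subsection{The Expansion Condition}

In both constructions we assign to each proper instance $G$ a number $D=D(G)\in\mathbb N$, computable in polynomial time, and prove the following.
\begin{condition}{(X)}
In time $2^{O(D)}\mathrm{poly}(|G|)$ one can either establish that $\rho(G)=0$, or compute a frame $X$ and an expansion
\[
\rho(G)=\sum_i\gamma_iW(X,\beta_i)\qquad\text{with}\qquad\sum_i|\gamma_i|\le4^{-D}Q^{-\varphi(X)}.
\]
If $D=0$ and $X$ is perfect, then $\rho(G)\in\{0,W(X)\}$.
\end{condition}

\begin{lemma}\label{lem:expansion}
If the template is $c$-stable, then \cond X implies \cond{R2} and \cond{R3}.
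\end{lemma}

\begin{proof}
By \cond S and the choice of $Q$, the expansion gives $|\rho(G)|\le4^{-D-\varphi(X)}$. If $D+\varphi(X)\ge1$, this is at most $\frac14$. Otherwise $\rho(G)\in\{0,W(X)\}$ with $X$ perfect. This proves \cond{R2}.

For \cond{R3}, return the empty frame and the empty list if $D>k$. Otherwise run the algorithm of \cond X. Return the empty frame and the empty list if it establishes $\rho(G)=0$ or if $\varphi(X)>k$. In the remaining case return the expansion.
\end{proof}

\subsection{Symmetric Matrices}

\begin{proof}[Proof of Lemma~\ref{lem:matrix}, the Matrix Lemma]
We encode a frame as a graph in which the degree of a vertex reveals its role.

\paragraph*{Sorts and spins.}
The \emph{sorts} are: one \emph{leaf} sort, two \emph{connector} sorts $\vout_\pi$ and $\vin_\pi$ for each direction $\pi$, and one sort for each label. Give them the degrees $1,3,5,\dots,R$, in this order. Group the sorts into \emph{classes}. All label sorts together form the class \emph{node}, and every other sort is a class by itself.

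Each sort other than the leaf has a \emph{profile}, which is a vector that counts neighbours by class. The sum of its entries is the degree of the sort.
\begin{itemize}
\item A label sort has one neighbour of class $\vout_\pi$ and one of class $\vin_\pi$, for each $\pi$.
\item The sort $\vout_\pi$ has one neighbour of class node and one of class $\vin_\pi$.
\item The sort $\vin_\pi$ has one neighbour of class node and one of class $\vout_\pi$.
\end{itemize}
In each case, all remaining neighbours are leaves.

Let $\Sp$ be the following set of \emph{basic spins}. There is one spin $*$ of the leaf sort. For each $s\in\Omega'$ there is a spin $s$, whose sort is the label of $s$, and there are spins $(\vout_\pi,s)$ and $(\vin_\pi,s)$ of the connector sorts. Define a symmetric 0-1 matrix $C$ on $\Sp$ by making exactly the following pairs adjacent:
\begin{itemize}
\item $*$ and any other basic spin;
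\item $s$ and $(\vout_\pi,s)$, and also $s$ and $(\vin_\pi,s)$;
\item $(\vout_\pi,s)$ and $(\vin_\pi,s')$, whenever $(s,s')\in R'_\pi$.
\end{itemize}

\paragraph*{The matrices.}
For each $a\in\Sp$, part (1) of the Interpolation Lemma gives a power sum $F_a(d)=\sum_\lambda n_{a,\lambda}\lambda^d$, with one variable for each class, that has the following values when $|d|$ is odd and at most $R$.
\begin{itemize}
\item For $a=*$, the value is $1$ if $|d|=1$, and $0$ otherwise.
\item For a connector spin, the value is $1$ at the profile of its sort, and $0$ otherwise.
\item For $a=s\in\Omega'$, the value is $\omega'(s)$ at the profile of its sort, and $0$ otherwise.
\end{itemize}
Choose an integer $K\geq1$ with $|F_a(d)|\le K^{|d|}$ for all $a$ and all $d\ne0$. Put
\[
\Lambda=4\,|\Sp|^4KQ^\theta,
\]
and let $e(d)=\sum_\mu n_\mu\mu^d$ be given by part (2) of the Interpolation Lemma. Let $\kappa$ be a common denominator of all the coefficients $n_{a,\lambda}$ and $n_\mu$.

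The matrix $E$ has $\kappa n_\mu$ indices for each $\mu$, and the entry between indices for $\mu$ and $\mu'$ is $\mu\mu'$. The matrix $B$ has $\kappa n_{a,\lambda}$ indices for each pair $(a,\lambda)$. The entry between indices for $(a,\lambda)$ and $(a',\lambda')$ is
\[
C_{a,a'}\cdot\lambda_{\mathrm{class}(a')}\cdot\lambda'_{\mathrm{class}(a)}.
\]
Both are symmetric integer matrices. Summing over $\mu$ or $\lambda$ separately at each vertex gives
\begin{align}
Z_E(G)&=\kappa^{|V|}\prod_{v\in V}e(\deg v),\label{eq:ZE}\\
Z_B(G)&=\kappa^{|V|}\sum_{\sigma:V\to\Sp}\ \prod_{\{u,v\}\in E(G)}C_{\sigma(u),\sigma(v)}\prod_{v\in V}F_{\sigma(v)}\bigl(d^\sigma(v)\bigr).\label{eq:ZB}
\end{align}
Here $d^\sigma(v)$ counts the edge ends at $v$ according to the class of the spin at the other end, so $|d^\sigma(v)|=\deg v$. In particular, $Z_E$ is positive on proper graphs and is computable in polynomial time.

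Call a vertex \emph{regular} if its degree is odd and at most $R$. Let $D$ be the sum of the degrees of the irregular vertices. By \eqref{eq:ZE},
\begin{equation}\label{eq:lower}
Z_E(G)\ge\kappa^{|V|}\Lambda^D,\qquad\text{with equality if }D=0.
\end{equation}
In a nonzero term of \eqref{eq:ZB}, each regular vertex has a spin of the sort that its degree indicates. Unless that sort is the leaf, the vertex also has the profile of that sort.

\paragraph*{Condition (R1).}
Given a perfect frame $X$, take a vertex for each node. Replace each $\pi$-edge $(v,v')$ by a path $v,a,b,v'$ through two new vertices, intended to have sorts $\vout_\pi$ and $\vin_\pi$. Attach pendant vertices until every node and every connector has the degree of its sort. The resulting graph $G_X$ is simple, connected if $X$ is, and has maximum degree at most $R$.

All vertices of $G_X$ are regular. In a nonzero term of \eqref{eq:ZB}, each connector copies the state of the adjacent node, and the middle edge of each path enforces $R'_\pi$. Hence $\rho(G_X)=W'(X)=W(X)$.

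\paragraph*{Condition (X).}
Let $G$ be any proper graph. A \emph{shape} is an assignment of sorts to its vertices under which every regular vertex has the sort of its degree and, unless it is a leaf, the profile of that sort. There are at most $D$ irregular vertices, so we can list all shapes in time $2^{O(D)}\mathrm{poly}(|G|)$. If there is no shape, then $\rho(G)=0$. Assume that there is one.

Define a frame $X$ as follows. Its nodes are the regular vertices of label sorts. Put $\pi v=v'$ if there is a walk $v,a,b,v'$ of regular vertices in which $a$ has sort $\vout_\pi$ and $b$ has sort $\vin_\pi$. Call such a walk \emph{complete}. The frame depends only on $G$, because the sorts of regular vertices do. The profiles show that each $\pi$ is a partial injection.

We claim that $h(X)\le D$. Fix a shape. From a hole $(v,\pi)$, go to the $\vout_\pi$-neighbour of $v$, then to its $\vin_\pi$-neighbour, and then to the node neighbour of that vertex, stopping at the first irregular vertex. Such a vertex is met, since $\pi v$ is undefined. Treat holes $(v,\pi^{-1})$ symmetrically. The profiles allow us to retrace the walk from its last edge. So different holes give different edge ends at irregular vertices, which proves the claim.

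Call a regular connector \emph{loose} if it lies on no complete walk. A loose connector is adjacent to an irregular vertex, or its neighbouring connector is regular and adjacent to one. So there are at most $2D$ loose connectors.

Let $Y$ consist of the irregular vertices, the loose connectors and the exposed nodes. Then $|Y|\le4D$. Fix an assignment $\zeta:Y\to\Sp$. Together with the degrees, it determines the sort of every vertex. If these sorts do not form a shape, then all terms of \eqref{eq:ZB} that extend $\zeta$ vanish. Suppose that they do form a shape.

The factors $F$ at the irregular vertices are now determined, and their product has absolute value at most $K^D$. The factors $C$ are determined on edges inside $Y$. They are also determined on edges at a vertex of the leaf sort, since they depend only on whether the other end has that sort too. Every other edge lies on a complete walk, because all connectors adjacent to an unexposed node lie on complete walks. Therefore the terms that extend $\zeta$ sum to
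\[
\kappa^{|V|}\,c_\zeta\,W'(X,\beta'_\zeta),\qquad|c_\zeta|\le K^D,
\]
where $\beta'_\zeta$ is the restriction of $\zeta$ to the exposed nodes and $c_\zeta$ is computable in polynomial time.

By the Square Lemma, $\rho(G)=\sum_\zeta\gamma_\zeta W(X,\beta_\zeta)$ with $\gamma_\zeta=\kappa^{|V|}c_\zeta N(X,\beta'_\zeta)/Z_E(G)$. Using \eqref{eq:lower} and $h(X)\le D$, we obtain
\[
\sum_\zeta|\gamma_\zeta|\le\frac{|\Sp|^{4D}K^DQ^{\theta D-\varphi(X)}}{\Lambda^D}=4^{-D}Q^{-\varphi(X)}.
\]
If $D=0$, there is a single $\zeta$ and $c_\zeta\in\{0,1\}$. If moreover $X$ is perfect, then $N=1$, so $\rho(G)\in\{0,W(X)\}$. This proves \cond X, and Lemma~\ref{lem:expansion} completes the proof.
\end{proof}

\subsection{Weighted Languages}

\begin{proof}[Proof of Lemma~\ref{lem:language}, the Language Lemma]
Here constraints have names, so no signs are needed to recognise them. There is a unary function symbol for each label and a binary function symbol for each direction.

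The language $B$ has domain $\Omega'$, and all element weights are $1$. The function for a label $\ell$ takes the value $\omega'(s)$ on states $s$ with label $\ell$, and $0$ on all other states. The function for $\pi$ is the indicator of $R'_\pi$.

Let $k=2|\Pi|+1$. For a variable $v$ of an instance, define $d(v)\in\mathbb N^k$ as follows. The coordinate $d_0(v)$ counts the unary constraints on $v$. The coordinates $d_{\pi,1}(v)$ and $d_{\pi,2}(v)$ count the $\pi$-constraints that have $v$ in the first and the second position, respectively. Put
\[
\Lambda=8\,|\Omega'|^{k+2}Q^{\theta(k+1)}.
\]
The language $E$ has domain $\{-1,1\}^k$, with the same coordinates. The element $z$ has weight $\prod_j(\Lambda^{-z_j}/2)$. Every unary function takes the value $\Lambda^{z_0}$ at $z$. The function for $\pi$ takes the value $\Lambda^{z_{\pi,1}+z'_{\pi,2}}$ at $(z,z')$. The sum defining $Z_E$ factorises:
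\[
Z_E(G)=\prod_v\prod_j\frac{\Lambda^{d_j(v)-1}+\Lambda^{1-d_j(v)}}2.
\]
Let $D=\sum_v\sum_j|d_j(v)-1|$. Then $Z_E(G)\ge(\Lambda/2)^D$, and $Z_E(G)=1$ if $D=0$.

A perfect frame $X$ gives an instance $G_X$, with a unary constraint for the label of each node and a binary constraint for each edge. This instance has $D=0$ and $Z_B(G_X)=W'(X)=W(X)$. This proves \cond{R1}.

Now let $G$ be any proper instance, and call a variable \emph{regular} if all coordinates of $d(v)$ equal $1$. The regular variables and the constraints among them form a frame $X$. There are at most $D$ irregular variables, and they occur at most $kD+D$ times in total. Each hole of $X$ comes from a different one of these occurrences, so $h(X)\le(k+1)D$.

Fix the values $\zeta$ of the irregular variables and of the exposed nodes. There are at most $|\Omega'|^{(k+2)D}$ choices. Every constraint outside $X$ involves only fixed variables and has a value in $[0,1]$. So the assignments that extend $\zeta$ contribute $c_\zeta W'(X,\beta'_\zeta)$ to $Z_B(G)$, with $c_\zeta\in[0,1]$. By the Square Lemma, $\rho(G)=\sum_\zeta\gamma_\zeta W(X,\beta_\zeta)$ with
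\[
\sum_\zeta|\gamma_\zeta|\le\frac{|\Omega'|^{(k+2)D}\,Q^{\theta(k+1)D-\varphi(X)}}{(\Lambda/2)^D}=4^{-D}Q^{-\varphi(X)}.
\]
If $D=0$ and $X$ is perfect, then $\rho(G)=W(X)$. This proves \cond X, and Lemma~\ref{lem:expansion} gives \cond{R2} and \cond{R3}.
\end{proof}

\end{document}
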